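\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}
\swapnumbers

\theoremstyle{definition}
\newtheorem{ssTheorem}[subsubsection]{Theorem}
\newtheorem{ssProposition}[subsubsection]{Proposition}
\newtheorem{ssLemma}[subsubsection]{Lemma}
\newtheorem{ssCorollary}[subsubsection]{Corollary}
\newtheorem{ssDefinition}[subsubsection]{Definition}
\newtheorem{ssExamples}[subsubsection]{Examples}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\coAlg}{coCAlg}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Sm}{Sm}
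\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\DMe}{\DM^{\mathrm{eff}}}
\newcommand{\op}{^{\mathrm{op}}}

\title{Algebraic models for rational motivic homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove analogs of the theorems of Sullivan and Quillen in unstable $\AA^1$-homotopy theory, over a field of characteristic zero in which $-1$ is a sum of squares. They concern motivic spaces with trivial birational cohomology, such as smooth retract rational varieties. If such a variety is $\AA^1$-nilpotent, then its rationalization is the sheaf of augmentations of its cochain algebra in Voevodsky motives. Simply connected rational spaces of this kind are classified by coalgebras in motives. The main step is a descent theorem: rational motivic $S^1$-spectra of positive weight satisfy \'etale descent, and therefore have transfers. As an application we compute all higher rational $\AA^1$-homotopy sheaves for a class of toric varieties. We close with examples showing that neither the condition on the field nor the birational condition can be removed.
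\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A smooth variety $X$ over a field $k$ has two rational homotopy types of a motivic nature. The first belongs to the $\AA^1$-homotopy theory of Morel and Voevodsky \cite{MV}. When $X$ is nilpotent in that theory, it has a rationalization $X_\QQ$, whose higher homotopy sheaves are the sheaves $\pi_n^{\AA^1}(X)\otimes\QQ$ \cite{AFH}. The second is algebraic. The diagonal makes the motive $M(X)$ into a coalgebra in the $\infty$-category $\DM=\DM(k,\QQ)$ of Voevodsky motives, and makes its dual $C^*(X)$ into a commutative algebra \cite{DCS,Iwanari}.

In topology, the corresponding two objects determine one another. Sullivan \cite{Sullivan} recovers the rationalization of a nilpotent space of finite type from its cochain algebra, and Quillen \cite{Quillen} identifies simply connected rational spaces with simply connected coalgebras. This is what makes rational homotopy groups computable. The problem we address is whether Voevodsky motives can play the same role for motivic spaces.

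The stable version has long been settled: if $-1$ is a sum of squares in $k$, then rational $\PP^1$-spectra are the same as rational motives, by a theorem of Morel and Cisinski--D\'eglise \cite[Chapter 16]{CD}. Unstably there is an obstacle. Anything reconstructed from rational motives satisfies Galois descent, while the homotopy sheaves of a motivic space need not do so, even rationally. For example, the free $\QQ$-vector space on the points of an elliptic curve occurs as such a sheaf. This sheaf is \emph{birational}: its sections do not change when we pass to a dense open subset. We will see that the obstacle disappears for spaces which have no cohomology with birational coefficients. We call such spaces \emph{generically acyclic} (Definition \ref{def:ga}). They include all smooth retract rational varieties and all spaces of the form $\Gm\wedge Y$.

\begin{ssTheorem}
\label{thm:A}
Let $k$ be a field of characteristic $0$ in which $-1$ is a sum of squares, and let $X$ be a nilpotent, generically acyclic motivic space over $k$. Then for every motivic space $Y$ there is a natural equivalence
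\[
\Hom(Y,X_\QQ)\simeq \Hom_{\coAlg(\DM)}\big(M(Y),M(X)\big).
\]
If $X$ is a smooth variety, then both sides are equivalent to
\[
\Hom_{\CAlg(\DM)}\big(C^*(X),C^*(Y)\big).
\]
\end{ssTheorem}

\noindent
In particular, the global sections of $X_\QQ$ are then the augmentations $C^*(X)\to\one$. The field may be $\CC$, a $p$-adic field, or a totally imaginary number field. The motive of $X$ need not be mixed Tate: for instance, $X$ may be the complement in $\AA^N$ of an arbitrary closed subset of codimension at least $3$. For a connected space which is not nilpotent, the algebra recovers the rational nilpotent completion (Variant \ref{var:completion}). In this form the result covers every smooth proper rational variety.

We also determine which coalgebras occur. Let $\DMe(1)\subset\DM$ be the subcategory of Tate twists $N(1)$ of effective motives $N$.

\begin{ssTheorem}
\label{thm:B}
Let $k$ be as above. The functor $X\mapsto M(X)$ is an equivalence between the following $\infty$-categories:
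\begin{enumerate}
\item pointed, simply connected, rational, generically acyclic motivic spaces;
\item coaugmented coalgebras $C=\one\oplus\bar C$ in $\DM$ such that $\bar C$ lies in $\DMe(1)$ and has no homology sheaves in degrees $<2$.
\end{enumerate}
\end{ssTheorem}

\noindent
Both theorems are proved in Section \ref{sec:proofs}, and the need for the hypotheses is discussed in Section \ref{sec:counter}.

The proofs have two parts. Let $\Dd$ be the $\infty$-category of $\AA^1$-invariant Nisnevich sheaves of complexes of $\QQ$-vector spaces, that is, of rational motivic $S^1$-spectra. Its objects come without transfers, and the Tate object $T$ is not invertible in it. In Section \ref{sec:abstract} we carry out the classical arguments with $\Dd$ in place of $\DM$. The remaining task is to compare the two categories, and this is the main new ingredient.

\begin{ssTheorem}
\label{thm:C}
Let $k$ be as above, and let $\Dd(1)\subset\Dd$ be the localizing tensor ideal generated by $T$. Every object of $\Dd(1)$ satisfies \'etale descent, and adding transfers is an equivalence
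\[
\Dd(1)\xrightarrow{\ \sim\ }\DMe(1).
\]
\end{ssTheorem}

\noindent
To prove this, we regard the failure of descent along a Galois extension $F'/F$ as an object of the category $\Dd$ over $F$. A transfer argument shows that this object is birational. On the other hand, we show that restriction of scalars preserves $\Dd(1)$, so that the same object has no nonzero maps to birational objects. It must therefore vanish. See Section \ref{sec:descent}.

Theorem \ref{thm:A} turns the computation of rational $\AA^1$-homotopy sheaves into the computation of a cotangent complex (Proposition \ref{prop:cotangent}). Here is a case in which the answer is explicit. We write $\Hh^p(\QQ(q))$ for the motivic cohomology sheaves.

\begin{ssCorollary}
\label{cor:D}
Let $k$ be as above, and let $X$ be a smooth complete split toric variety over $k$ in whose fan any two rays span a cone. Then for all $n\ge2$,
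\[
\pi_n^{\AA^1}(X)\otimes\QQ\;\simeq\;\bigoplus_{j,q\ge1}\Hh^{2q-j-n}\big(\QQ(q)\big)^{\oplus\varepsilon_{j,q}},
\]
where $\varepsilon_{j,q}$ counts the variables of homological degree $j$ and weight $q$ in the minimal model of the Stanley--Reisner ring of the fan.
\end{ssCorollary}

\noindent
See Section \ref{sec:toric} for the details. The lowest homotopy sheaves of toric varieties were studied integrally by Asok--Doran \cite{AD} and Wendt \cite{Wendt}.

The closest earlier work known to us is the following. Asok, Fasel and Hopkins \cite{AFH} construct the rationalization of a nilpotent motivic space, and determine it for motivic spheres and for certain groups and homogeneous spaces. Voevodsky \cite{VoeEM} computes motives of motivic Eilenberg--MacLane spaces. Guzm\'an \cite{Guzman} obtains models in the style of Goerss, using presheaves of simplicial coalgebras without transfers. The algebra $C^*(X)$ is due to Dan-Cohen--Schlank \cite{DCS} and Iwanari \cite{Iwanari}. Iwanari also introduces its cotangent motive and relates it, through Betti realization, to the homotopy groups of $X(\CC)$. The tower of Section \ref{sec:tower} is the coalgebra form of his motivic Sullivan model; the associated fiber sequences of augmentation spaces appear in Dan-Cohen \cite[\S2.1]{DC}.

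As for Theorem \ref{thm:C}, transfers in positive weight have been studied by Levine \cite{Levine} for slices, and by Morel \cite{Morel}, Bachmann--Yakerson \cite{BY}, Bachmann \cite{Bachmann} and Feld \cite{Feld} for homotopy sheaves. The suspension theorem of Asok--Bachmann--Hopkins \cite{ABH} compares unstable and stable homotopy in a range of degrees, in weight at least $2$. Much of that work is integral. Our comparison is only rational, but it holds in all degrees and begins in weight $1$. Its proof uses the transfer along a monic polynomial, as in \cite{Morel}, and Suslin's notion of a rationally contractible presheaf \cite{Suslin}.

\subsection{Notation and Terminology}
\label{sec:notation}
We use the language of \cite{HTT,HA}. Mapping spaces are denoted by $\Hom$, and mapping complexes by $\RHom$. Algebras are commutative and coalgebras are cocommutative, both in the homotopy coherent sense. Complexes are indexed homologically unless we say otherwise.

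All fields have characteristic $0$. We write $\Sm_k$ for the category of smooth separated $k$-schemes of finite type. Sheaves are taken in the Nisnevich topology, and stalks are taken at henselian local schemes. A \emph{motivic space} is an $\AA^1$-invariant sheaf of spaces on $\Sm_k$; these form the $\infty$-category $\Spc$. A smooth variety is regarded as a motivic space through its $\AA^1$-localization.

A sheaf of complexes is \emph{$n$-connective} if its homology sheaves vanish in degrees $<n$. A sheaf of spaces is $n$-connective if its stalks are $(n-1)$-connected. A pointed simply connected motivic space is \emph{rational} if its homotopy sheaves are sheaves of $\QQ$-vector spaces.

With rational coefficients, the invariants and the coinvariants of a finite group both agree with the image of the averaging idempotent. They therefore commute with exact functors and may be computed in the homotopy category.

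\section{Algebraic models without transfers}
\label{sec:abstract}

In this section $k$ is any field of characteristic $0$.

\subsection{Coalgebras and their spaces of points}

We first set up the adjunction between spaces and coalgebras.

\subsubsection{Definition of the space of points}
\label{par:points}
Let $\Shv_\QQ$ be the $\infty$-category of sheaves on $\Sm_k$ with values in the derived $\infty$-category of $\QQ$. Since Nisnevich descent is a condition on finite limits, colimits in $\Shv_\QQ$ are computed sectionwise. Let $\Dd=\Dd_k$ be the full subcategory of $\AA^1$-invariant objects, and let $L:\Shv_\QQ\to\Dd$ be the localization functor, which is symmetric monoidal. For a sheaf of spaces $X$, we write $\QQ[X]\in\Shv_\QQ$ for its sheaf of rational chains, and we put
\[
h(X)=L\QQ[X].
\]
The functor $h:\Spc\to\Dd$ takes products to tensor products and has a right adjoint $\Omega^\infty$. It lifts to a functor $h:\Spc\to\coAlg(\Dd)$. The lift preserves colimits, because colimits of coalgebras are computed on underlying objects. Its right adjoint is given by
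\[
\Pt(C)(U)=\Hom_{\coAlg(\Dd)}\big(h(U),C\big).
\]
We call $X$ \emph{reflexive} if the unit $X\to\Pt h(X)$ is an equivalence. The point is reflexive, since $\one$ is the final coalgebra.

\subsubsection{Connectivity}
\label{par:conn}
We write $\Dd_{\ge n}$ for the $n$-connective objects of $\Dd$. We will need two facts.
\begin{itemize}
\item[(a)] The functor $L$ preserves $n$-connectivity. This is Morel's stable connectivity theorem \cite{MorelConn}. In particular $\Dd_{\ge m}\otimes\Dd_{\ge n}\subset\Dd_{\ge m+n}$.
\item[(b)] The Nisnevich topos of $U\in\Sm_k$ has homotopy dimension at most $\dim U$; see \cite[\S3.1]{MV} and \cite[\S7.2.1]{HTT}. Thus if $E$ is $n$-connective, then $E(U)$ is $(n-\dim U)$-connective.
\end{itemize}
By (b), a map from $E$ to a tower $\{E_s\}$ in $\Dd$ identifies $E$ with $\lim E_s$ whenever the connectivity of $\fib(E\to E_s)$ tends to infinity. Likewise, the sum of a family of objects whose connectivity tends to infinity agrees with its product. Finally, if the transition maps in a tower of sheaves of spaces become arbitrarily highly connected, then so do the projections from its limit.

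\medskip

Universal properties of coalgebras cannot in general be checked on underlying objects. The following lemma checks them on tensor powers instead. We write $\Gamma^jV=(V^{\otimes j})^{h\Sigma_j}$.

\begin{ssLemma}
\label{lem:powers}
Let $C$ be a coalgebra in $\Dd$.
\begin{enumerate}
\item Let $C\to\{C_i\}$ be a cone over a tower of coalgebras or over a cosimplicial coalgebra. If $C^{\otimes n}\to\lim_i C_i^{\otimes n}$ is an equivalence in $\Dd$ for every $n\ge0$, then the cone is a limit in $\coAlg(\Dd)$.
\item Let $V\in\Dd_{\ge1}$ and let $C\to V$ be a map in $\Dd$. Assume that the map $C\to\prod_{j\ge0}\Gamma^jV$ obtained from the iterated comultiplications is an equivalence. Then $C$ is cofree on $V$: for every coalgebra $B$,
\[
\Hom_{\coAlg(\Dd)}(B,C)\xrightarrow{\ \sim\ }\Hom_\Dd(B,V).
\]
\item Let $\Psi:\Dd\to\Ee$ be a symmetric monoidal functor and let $B$ be a coalgebra. If $\Psi$ induces an equivalence on $\Hom_\Dd(B,C^{\otimes n})$ for every $n\ge0$, then it induces an equivalence on $\Hom_{\coAlg(\Dd)}(B,C)$.
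\end{enumerate}
\end{ssLemma}

\begin{proof}
Fix a coalgebra $B$, and a small full symmetric monoidal subcategory $\Dd_0\subset\Dd$ containing all the objects in question. Let $\Pp$ be the $\infty$-category of presheaves of spaces on $\Dd_0\op$, with Day convolution. The Yoneda embedding $y:\Dd_0\op\to\Pp$ is symmetric monoidal \cite[\S4.8.1]{HA}, so that
\[
\Hom_{\coAlg(\Dd)}(B,C)=\Hom_{\CAlg(\Pp)}(yC,yB).
\]
For algebras $A$ and $R$ in $\Pp$, the monadic resolution of $A$ gives
\[
\Hom_{\CAlg(\Pp)}(A,R)=\lim_{[m]\in\Delta}\Hom_\Pp(\Sym^{\circ m}A,R).
\]
Each iterate $\Sym^{\circ m}A$ is a colimit of tensor powers of $A$, naturally in $A$. We deduce the following principle. If a map of algebras, in either variable, induces equivalences on all the spaces $\Hom_\Pp(A^{\otimes n},R)$, then it induces an equivalence on $\Hom_{\CAlg(\Pp)}(A,R)$.

For (1), we apply the principle to $\colim_i yC_i\to yC$, with $R=yB$. The colimit is sifted, so it is computed in $\Pp$, and its $n$th tensor power is $\colim_i y(C_i^{\otimes n})$.

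For (2), we apply it to $\Sym(yV)\to yC$. What has to be checked is that
\[
C^{\otimes n}\to\prod_{j_1,\dots,j_n}\Gamma^{j_1}V\otimes\cdots\otimes\Gamma^{j_n}V
\]
is an equivalence. The displayed factor is $(j_1+\dots+j_n)$-connective. So the product is a sum, and the claim follows from the case $n=1$.

For (3), choose a small full symmetric monoidal subcategory of $\Ee$ containing $\Psi(\Dd_0)$. Left Kan extension along $\Psi$ is a symmetric monoidal functor between the two categories of presheaves. If $\Psi^*$ is its right adjoint, we apply the principle to the map of algebras $yB\to\Psi^*y(\Psi B)$, with $A=yC$.
\end{proof}

\subsection{Nilpotent spaces}

\subsubsection{Definition of nilpotence and rationalization}
\label{par:nilp}
A pointed motivic space $X$ is \emph{nilpotent} if it is the limit of a tower of pointed spaces
\[
X_0=\ast,\qquad X_{i+1}=\fib\big(X_i\to K(A_i,n_i)\big),
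\]
in which the $A_i$ are strictly $\AA^1$-invariant sheaves, $n_i\ge2$, and $n_i\to\infty$. The $\AA^1$-nilpotent spaces of \cite[\S3]{AFH} have such towers. So do all pointed simply connected motivic spaces, because their homotopy sheaves are strictly $\AA^1$-invariant \cite[Chapter 6]{Morel}.

We recall the construction of $X_\QQ$; compare \cite[\S4]{AFH}. Suppose that $X_i\to Y_i$ is a map of motivic spaces which is a rationalization on stalks. Then $\QQ[X_i]\simeq\QQ[Y_i]$, so the map $X_i\to K(A_i\otimes\QQ,n_i)$ extends over $Y_i$. Let $Y_{i+1}$ be the fiber of the extension. The map $X_{i+1}\to Y_{i+1}$ is again a rationalization on stalks. Starting from $Y_0=\ast$, we put $X_\QQ=\lim Y_i$. By paragraph \ref{par:conn}, the map $X\to X_\QQ$ is a rationalization on stalks.

\begin{ssProposition}
\label{prop:nilp}
If $X$ is nilpotent, then $X_\QQ$ is reflexive, and consequently
\[
X_\QQ\simeq\Pt h(X).
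\]
\end{ssProposition}

We give the proof in paragraphs \ref{lem:cofree}--\ref{par:nilpproof}.

\begin{ssLemma}
\label{lem:cofree}
For $V\in\Dd_{\ge1}$, the counit $h(\Omega^\infty V)\to V$ makes $h(\Omega^\infty V)$ the cofree coalgebra on $V$. In particular, $\Omega^\infty V$ is reflexive.
\end{ssLemma}

\begin{proof}
Consider the map
\[
\QQ[\Omega^\infty V]\to\prod_{j\le N}(V^{\otimes j})^{h\Sigma_j},
\]
with tensor powers formed in $\Shv_\QQ$. The rational homology of a connected rational infinite loop space is the symmetric coalgebra on its homotopy groups. Applying this to the stalks, we see that the fiber of our map is $(N+1)$-connective. It remains so after applying $L$. Letting $N$ grow, we obtain $h(\Omega^\infty V)\simeq\prod_j\Gamma^jV$, and Lemma \ref{lem:powers}(2) applies.

It follows that $\Pt h(\Omega^\infty V)(U)\simeq\Hom_\Dd(h(U),V)=(\Omega^\infty V)(U)$. This equivalence is left inverse to the unit, which is therefore an equivalence too.
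\end{proof}

\begin{ssLemma}
\label{lem:EM}
Let $X\to B$ be a map of motivic spaces with $B$ pointed and simply connected, and let $X'$ be its fiber. Then
\[
h(X')\simeq h(X)\times_{h(B)}\one\qquad\text{in }\coAlg(\Dd).
\]
\end{ssLemma}

\begin{proof}
In any $\infty$-category with finite products, a fiber product $X\times_B\ast$ is the same as a limit of the cosimplicial cobar construction $X\times B^\bullet$. Products of coalgebras are tensor products. So we must show that $h(X')\to h(X\times B^\bullet)$ is a limit cone of coalgebras.

For ordinary spaces with $B$ simply connected, the theorem of Eilenberg and Moore says that $\QQ[X']\simeq\Tot\QQ[X\times B^\bullet]$; see \cite{Dwyer}. The $s$th layer in the tower of partial totalizations is
\[
\QQ[X]\otimes\widetilde\QQ[B]^{\otimes s}[-s],
\]
where the tilde denotes reduced chains, and this layer is $s$-connective. Hence the fiber of
\[
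\QQ[X']\to\Tot_s\QQ[X\times B^\bullet]
\]
is $(s+1)$-connective. Since $\Tot_s$ is a finite limit, it commutes with stalks and with $L$. So the same estimate holds for sheaves, and then for $h$ in place of $\QQ[-]$. Thus $h(X')\simeq\Tot h(X\times B^\bullet)$ in $\Dd$.

Applying this to the $n$th Cartesian power of $X\to B$, we obtain the same statement for $n$th tensor powers. We conclude by Lemma \ref{lem:powers}(1).
\end{proof}

\subsubsection{}
\label{par:hirsch}
By a \emph{Hirsch step} over $X$ we mean the fiber of a map $X\to\Omega^\infty V$ with $V\in\Dd_{\ge2}$. Since $\Pt$ preserves limits, the two preceding lemmas show that a Hirsch step over a reflexive space is reflexive.

\subsubsection{}
\label{par:nilpproof}
In particular, the spaces $Y_i$ of paragraph \ref{par:nilp} are reflexive. For fixed $n$, the maps $(X_\QQ)^n\to Y_i^n$ become arbitrarily highly connected, so $h(X_\QQ)^{\otimes n}\simeq\lim_i h(Y_i)^{\otimes n}$. By Lemma \ref{lem:powers}(1),
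\[
\Pt h(X_\QQ)\simeq\lim\Pt h(Y_i)\simeq\lim Y_i=X_\QQ.
\]
Since $h(X)\simeq h(X_\QQ)$, Proposition \ref{prop:nilp} follows. \qed

\subsection{The tower of a coalgebra}
\label{sec:tower}

We now start from a coalgebra and construct its space of points one step at a time. The construction is dual to Iwanari's \cite{Iwanari}.

\begin{ssProposition}
\label{prop:tower}
Let $c\in\{1,2\}$, and let $C=\one\oplus\bar C$ be a coaugmented coalgebra with $\bar C\in\Dd_{\ge c}$. There is a tower of Hirsch steps
\[
X_0=\ast,\qquad X_{i+1}=\fib(X_i\to\Omega^\infty V_i),
\]
with compatible coalgebra maps $f_i:C\to h(X_i)$, having the following properties.
\begin{enumerate}
\item The space $X_i$ is $c$-connective, and $V_i=\cof(f_i)$ is $m_i$-connective, where $m_i=c+1+i(c-1)$.
\item There are maps $r_i:h(X_{i+1})\to C$ in $\Dd$ such that $r_if_{i+1}$ is homotopic to the identity and $f_ir_i$ is homotopic to the transition map.
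\item We have $C\simeq\lim h(X_i)$ in $\Dd$, and $\Pt(C)\simeq\lim X_i$.
\item If $c=2$, then $\Pt(C)$ is simply connected and rational, and the counit $h(\Pt C)\to C$ is an equivalence.
\end{enumerate}
\end{ssProposition}

We give the proof in paragraphs \ref{par:step}--\ref{par:limit}.

\subsubsection{}
\label{par:step}
We take $f_0$ to be the counit, so that $V_0\simeq\bar C[1]$. Suppose $f_i$ has been constructed and satisfies (1). The map $h(X_i)\to V_i$ is adjoint to a map $X_i\to\Omega^\infty V_i$, and we define $X_{i+1}$ to be its fiber. The composite $h(X_{i+1})\to h(X_i)\to V_i$ comes with a nullhomotopy, which defines a map
\[
r_i:h(X_{i+1})\to\fib\big(h(X_i)\to V_i\big)\simeq C.
\]
By Lemmas \ref{lem:cofree} and \ref{lem:EM}, a lift of $f_i$ to a coalgebra map $C\to h(X_{i+1})$ is the same as a nullhomotopy of the composite $C\to V_i$. Let $f_{i+1}$ correspond to the tautological nullhomotopy. Then (2) holds by construction.

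\subsubsection{}
We check (1) for $i+1$. Write $m=m_i$ and $B=\Omega^\infty V_i$. Since $B$ is $m$-connective and $m\ge c+1$, the fiber $X_{i+1}$ is $c$-connective. Consider the maps of sheaves
\[
\QQ[X_i]/\QQ[X_{i+1}]\longrightarrow\widetilde\QQ[B]\longrightarrow V_i.
\]
Each stalk of $B$ has a cell structure with one vertex and with all other cells of dimension $e\ge m$. Accordingly, on stalks, the fiber of the first map has an increasing filtration whose graded pieces are sums of shifts $\widetilde\QQ[X_{i+1}][e]$. It is therefore $(m+c)$-connective. The fiber of the second map is $2m$-connective, by the description of the homology of $B$ used in Lemma \ref{lem:cofree}. So the fiber $N$ of the composite is $(m+c)$-connective, and the same is true of $LN$.

By the octahedral axiom, $\fib(r_i)\simeq LN[-1]$. Since $f_{i+1}$ is a section of $r_i$, we have $V_{i+1}\simeq\fib(r_i)$. Hence $V_{i+1}$ is $(m+c-1)$-connective, as required.

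\subsubsection{}
\label{par:limit}
The relations in (2) pass to tensor powers. They show that for each $n$ and each $U$, the homology groups of the tower $\{h(X_i)^{\otimes n}(U)\}_i$ are pro-isomorphic to those of $C^{\otimes n}(U)$. By the Milnor exact sequence, $C^{\otimes n}\simeq\lim_i h(X_i)^{\otimes n}$. Now (3) follows from Lemma \ref{lem:powers}(1), since the $X_i$ are reflexive (paragraph \ref{par:hirsch}).

Let $c=2$. The coaugmentation provides compatible base points, and the long exact sequences of homotopy sheaves show that each $X_i$ is rational. Since $m_i\to\infty$, the projections $\Pt(C)\to X_i$ become arbitrarily highly connected. So $\Pt(C)$ is simply connected and rational, and the composite
\[
h(\Pt C)\to C\xrightarrow{\ \sim\ }\lim h(X_i)
\]
is an equivalence. This proves (4), and with it Proposition \ref{prop:tower}. \qed

\begin{ssCorollary}
\label{cor:quillen}
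The functor $h$ is an equivalence from pointed simply connected rational motivic spaces to coaugmented coalgebras $\one\oplus\bar C$ in $\Dd$ with $\bar C\in\Dd_{\ge2}$.
\end{ssCorollary}

\begin{proof}
The functor takes values in these coalgebras by \ref{par:conn}(a). It is fully faithful by Proposition \ref{prop:nilp} and essentially surjective by Proposition \ref{prop:tower}(4).
\end{proof}

\subsubsection{Definition of the rational nilpotent completion}
\label{par:completion}
Let $X$ be any pointed connected motivic space, and apply Proposition \ref{prop:tower} to $C=h(X)$ with $c=1$. We obtain compatible maps $X\to X_i$. If $Y$ is obtained from the point by finitely many Hirsch steps, then
\[
\colim_i\Hom(X_i,Y)\xrightarrow{\ \sim\ }\Hom(X,Y).
\]
Indeed, this holds for $Y=\Omega^\infty V$ by \ref{prop:tower}(2), and filtered colimits commute with fibers. So $\{X_i\}$ is the universal pro-object of this kind under $X$, and we call its limit the \emph{rational nilpotent completion} of $X$. By \ref{prop:tower}(3), the completion is equivalent to $\Pt h(X)$.

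\section{Comparison with Voevodsky motives}

\subsection{Review of birational objects and transfers}

\subsubsection{}
\label{par:tate}
Let
\[
T=h(\PP^1)/h(\infty)\simeq h(\AA^1)/h(\Gm),
\]
and let $\Dd(1)=\Dd_k(1)$ be the localizing subcategory of $\Dd$ generated by the objects $T\otimes h(Y)$ with $Y\in\Sm_k$. It is a tensor ideal. We call $B\in\Dd$ \emph{birational} if $B(Y)\to B(U)$ is an equivalence for every dense open immersion $U\subset Y$ in $\Sm_k$.

We will use homotopy purity \cite[\S3, Theorem 2.23]{MV} in the following form. If $Z\subset Y$ is a smooth closed subscheme of codimension $d$ with trivialized normal bundle, then
\[
\tag{*}
h(Y)/h(Y\smallsetminus Z)\simeq T^{\otimes d}\otimes h(Z),
\]
compatibly with pullback along \'etale maps. The following consequence is standard.

\begin{ssLemma}
\label{lem:orth}
An object $E$ lies in $\Dd(1)$ if and only if $\RHom(E,B)=0$ for every birational $B$.
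\end{ssLemma}

\begin{proof}
Each generator of $\Dd(1)$ has the form $h(Y)/h(U)$ with $U$ dense in $Y$. Conversely, every such quotient lies in $\Dd(1)$: we stratify $Y\smallsetminus U$ by smooth subschemes with trivial normal bundles and apply \ref{par:tate}(*). So the birational objects form the right orthogonal of $\Dd(1)$. A localizing subcategory generated by a set of objects is the left orthogonal of its right orthogonal.
\end{proof}

\begin{ssDefinition}
\label{def:ga}
A motivic space $X$ is \emph{generically acyclic} if the fiber of $h(X)\to\one$ lies in $\Dd(1)$. Equivalently, $B(\Spec k)\to\RHom(h(X),B)$ is an equivalence for every birational $B$.
\end{ssDefinition}

\begin{ssExamples}
For any pointed $Y$, the space $\Gm\wedge Y$ is generically acyclic. The class of generically acyclic spaces is closed under finite products and pointed colimits.

Now let $X$ be a smooth retract rational variety. This means that some dense open $U\subset X$ is a retract of a nonempty open $V\subset\AA^N$. If $B$ is birational, then $B(\Spec k)\to B(V)$ is an equivalence. Hence so is its retract $B(\Spec k)\to B(U)\simeq B(X)$, and $X$ is generically acyclic.
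\end{ssExamples}

\subsubsection{Results quoted from the literature}
\label{par:quoted}
Let $\gamma^*:\Dd\rightleftarrows\DMe:\gamma_*$ be the adjunction which adds and forgets transfers. The functor $\gamma^*$ is symmetric monoidal, and $M(X)=\gamma^*h(X)$. The homology sheaves of an effective motive $N$ are by definition those of $\gamma_*N$.
\begin{itemize}
\item[(a)] The functor $\gamma_*$ is fully faithful, and its image consists of the objects of $\Dd$ satisfying \'etale (hyper)descent. This is Ayoub's comparison theorem \cite[Th\'eor\`eme B.1]{Ayoub}, together with the agreement of Nisnevich and \'etale motives with transfers over $\QQ$ \cite[Lecture 14]{MVW}.
\item[(b)] The functor $\DMe\to\DM$ is fully faithful \cite{VoeCanc}, and the motive of a smooth variety is dualizable in $\DM$ \cite[Lecture 20]{MVW}.
\item[(c)] An object $E\in\Shv_\QQ$ satisfies \'etale (hyper)descent if and only if $E(Y)\simeq E(Y')^{hG}$ for every finite \'etale Galois cover $Y'\to Y$ of connected smooth schemes, with group $G$ \cite[Theorem 3.3.23]{CD}.
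\item[(d)] The endomorphism ring of $T$ in the homotopy category of $\Dd$ is $GW(k)\otimes\QQ$, where $GW(k)$ is the Grothendieck--Witt ring \cite[Corollary 6.43]{Morel}.
\item[(e)] For a finitely generated field extension $F/k$, base change $E\mapsto E_F$ is a colimit preserving functor $\Dd_k\to\Dd_F$ which sends $h(Y)$ to $h(Y_F)$. The value of $E_F$ on a smooth $F$-scheme is the colimit of the values of $E$ on its smooth models over $k$ \cite[Appendix A]{Hoyois}.
\end{itemize}

\subsection{Galois descent in positive weight}
\label{sec:descent}

From now on, except in Section \ref{sec:counter}, we assume that $-1$ is a sum of squares in $k$. The same then holds in every extension of $k$. Our goal here is Theorem \ref{thm:C}, whose proof occupies paragraphs \ref{par:defect}--\ref{par:Cproof}.

\subsubsection{Definition of the defect}
\label{par:defect}
Let $G$ be a finite group and let $Y'\to Y$ be a $G$-torsor in $\Sm_k$. For a smooth $Y$-scheme $W$ we put
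\[
\delta(W)=\cof\big(h(W\times_YY')_{hG}\to h(W)\big).
\]
Thus $E\in\Dd$ satisfies descent along $Y'\to Y$ if and only if $\RHom(\delta(Y),E)=0$. The functor $\delta$ is $\AA^1$-invariant and takes elementary Nisnevich squares to pushouts. It vanishes on every $W$ which admits a $Y$-morphism to $Y'$, since the torsor is trivial over such a $W$. For a subscheme $W_0\subset W$ smooth over $Y$, we write $\delta(W,W_0)$ for the cofiber of $\delta(W_0)\to\delta(W)$.

\begin{ssLemma}
\label{lem:monic}
Suppose that $Y'$ is isomorphic over $Y$ to the zero scheme in $\AA^1_Y$ of a monic polynomial $f$. Then $T\otimes\delta(Y)=0$.
\end{ssLemma}

\begin{proof}
Since $-1$ is a sum of squares, the Witt ring of $k$ is torsion, and $GW(k)\otimes\QQ=\QQ$. Let $n=\deg f$. The endomorphism of $T$ induced by $t\mapsto t^n$ is nonzero, because it acts on $\gamma^*T=\QQ(1)[2]$ as multiplication by $n$. By \ref{par:quoted}(d), it is invertible.

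The polynomial $f$ defines an endomorphism of the pair $(\PP^1_Y,\infty)$ over $Y$. The monic polynomials $(1-s)f(t)+st^n$ give an $\AA^1$-homotopy from $f$ to $t^n$. Hence $f$ acts invertibly on $\delta(\PP^1_Y,\infty)=T\otimes\delta(Y)$. It follows that the composite
\[
\delta(\PP^1_Y,\infty)\xrightarrow{\ f\ }\delta(\PP^1_Y,\infty)\xrightarrow{\ \sim\ }\delta(\PP^1_Y,\PP^1_Y\smallsetminus0)
\]
is an equivalence. As $f^{-1}(0)=Y'$, this composite factors through $\delta(\PP^1_Y,\PP^1_Y\smallsetminus Y')$. It is enough to show that this last object vanishes.

The preimage of $Y'$ under the \'etale map $\PP^1_{Y'}\to\PP^1_Y$ is $Y'\times_YY'$, in which the diagonal is open and closed. Let $W\subset\PP^1_{Y'}$ be obtained by removing the part of this preimage which lies off the diagonal. Then $W$ is a Nisnevich neighborhood of $Y'$ in $\PP^1_Y$, so
\[
\delta(\PP^1_Y,\PP^1_Y\smallsetminus Y')\simeq\delta(W,W\smallsetminus Y').
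\]
The right hand side is zero, because $W$ maps to $Y'$ over $Y$.
\end{proof}

\begin{ssLemma}
\label{lem:generic}
For any $G$-torsor $Y'\to Y$ and any dense open $U\subset Y$, the map $\delta(U)\to\delta(Y)$ is an equivalence.
\end{ssLemma}

\begin{proof}
A finite \'etale algebra over an infinite field is generated by one element. So we may filter $Y\smallsetminus U$ by closed subsets in such a way that each successive difference is smooth and connected, has trivial normal bundle, and carries a restricted torsor as in Lemma \ref{lem:monic}. By induction we may assume that $Z=Y\smallsetminus U$ is a single such stratum. Its codimension $d$ is at least $1$.

We apply \ref{par:tate}(*) to $Z\subset Y$ and to its preimage in $Y'$. The two equivalences are compatible, in the homotopy category, with the projection and with the action of $G$. Hence $\delta(Y,U)\simeq T^{\otimes d}\otimes\delta(Z)$, where $\delta(Z)$ is the defect of the restricted torsor. This vanishes by Lemma \ref{lem:monic}.
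\end{proof}

\subsubsection{Rational contractions}
\label{par:contraction}
The following notion is due to Suslin \cite{Suslin}. For a presheaf of complexes $P$ on $\Sm_F$, put
\[
P^+(Y)=\colim_V P(V),
\]
where $V$ runs over the open neighborhoods of $Y\times\{0,1\}$ in $Y\times\AA^1$. This is again a presheaf, and it is functorial in $P$. Pullback gives a natural map $P\to P^+$, and the two evaluations $e_0,e_1:P^+\to P$ are left inverse to it. A \emph{rational contraction} of $P$ is a map $\sigma:P\to P^+$ with $e_0\sigma=\mathrm{id}$ and $e_1\sigma=0$.

Suppose that $P$ has a rational contraction and that $B\in\Dd_F$ is birational. Each $V$ is dense in $Y\times\AA^1$, so $B\to B^+$ is an equivalence, and $e_0\simeq e_1$ on $B^+$. For any map of presheaves $\phi:P\to B$ we then have
\[
\phi\simeq e_0\phi^+\sigma\simeq e_1\phi^+\sigma\simeq0.
\]
The same applies to the shifts of $B$. By Lemma \ref{lem:orth}, the $\AA^1$-localization of the sheaf associated to $P$ lies in $\Dd_F(1)$.

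\begin{ssLemma}
\label{lem:weil}
Let $F'/F$ be a finite field extension, and define $p_*:\Dd_{F'}\to\Dd_F$ by $(p_*E)(Y)=E(Y_{F'})$. Then $p_*$ carries $\Dd_{F'}(1)$ into $\Dd_F(1)$.
\end{ssLemma}

\begin{proof}
The same formula defines $p_*$ on presheaves and on sheaves. It preserves colimits of sheaves, as these are computed sectionwise.

We first check that $p_*$ commutes with $L$. It preserves $\AA^1$-invariant objects, so we must show that it preserves the kernel of $L$. As a localizing subcategory, this kernel is generated by the sheaves $N=\QQ[\AA^1\times W]/\QQ[\{0\}\times W]$. Scaling $\AA^1$ defines a map $N\to N(-\times\AA^1)$ whose evaluations at $1$ and at $0$ are the identity and zero. The sheaf $p_*N$ inherits such a map, and therefore $Lp_*N=0$.

Now fix $W\in\Sm_{F'}$. It is enough to show that $p_*(T\otimes h(W))$ lies in $\Dd_F(1)$. Define a presheaf of vector spaces on $\Sm_{F'}$ by
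\[
P(Z)=\bigoplus_{Z_a}\QQ\big[\Hom(Z_a,\Gm\times W)\big]\big/\QQ\big[\Hom(Z_a,\{1\}\times W)\big],
\]
where $Z_a$ runs over the connected components of $Z$. If $P^\sharp$ is the associated sheaf of complexes, then $LP^\sharp\simeq T[-1]\otimes h(W)$.

The map $p_*P\to p_*P^\sharp$ is an equivalence on stalks. Indeed, the base change to $F'$ of a henselian local scheme is a finite disjoint union of henselian local schemes, and both $P$ and $P^\sharp$ take finite disjoint unions to products. So $p_*LP^\sharp$ is the $\AA^1$-localization of the sheaf associated to $p_*P$. By paragraph \ref{par:contraction}, it remains to find a rational contraction of $p_*P$.

The vector space $(p_*P)(Y)$ is spanned by pairs $(u,w)$, where $u$ is a unit on a component $Z_a$ of $Y_{F'}$ and $w$ is a map $Z_a\to W$. Let $s$ be the coordinate on $\AA^1$. The function $(1-s)u+s$ on $Z_a\times\AA^1$ has no zeros over $s=0$ or $s=1$. Its zero locus has closed image in $Y\times\AA^1$, since $Z_a\to Y$ is finite. The complement $V$ of this image is thus an open neighborhood of $Y\times\{0,1\}$, and we may put
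\[
\sigma(u,w)=\big((1-s)u+s,\;w\big)\in(p_*P)(V).
\]
This formula is compatible with pullback in $Y$ and gives zero when $u=1$. It therefore defines a map $\sigma:p_*P\to(p_*P)^+$. We have $e_0\sigma(u,w)=(u,w)$ and $e_1\sigma(u,w)=(1,w)=0$, as required.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:C}}
\label{par:Cproof}
Let $E\in\Dd_k(1)$. Let $Y'\to Y$ be a Galois cover as in \ref{par:quoted}(c), and let $F'/F$ be the corresponding extension of function fields. Consider the object
\[
N=\fib\big(E_F\to(p_*E_{F'})^{hG}\big)\in\Dd_F.
\]
Base change preserves the generators of $\Dd(1)$, so $E_F\in\Dd_F(1)$ and $E_{F'}\in\Dd_{F'}(1)$. By Lemma \ref{lem:weil}, the object $p_*E_{F'}$ lies in $\Dd_F(1)$, and hence so does its summand of invariants. Thus $N\in\Dd_F(1)$.

On the other hand, for $W\in\Sm_F$ we have
\[
N(W)=\RHom\big(\delta(W),E_F\big),
\]
where $\delta$ is the defect of the torsor $W_{F'}\to W$. By Lemma \ref{lem:generic}, applied over the field $F$, the object $N$ is birational. By Lemma \ref{lem:orth}, its identity map is zero, so $N=0$.

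We return to the torsor $Y'\to Y$. Using Lemma \ref{lem:generic} over $k$, and then \ref{par:quoted}(e), we find that
\[
\RHom\big(\delta(Y),E\big)\simeq\colim_{U}\RHom\big(\delta(U),E\big)\simeq N(\Spec F)=0,
\]
where $U$ runs over the dense open subschemes of $Y$. By \ref{par:quoted}(c), $E$ satisfies \'etale descent.

By \ref{par:quoted}(a), the unit $E\to\gamma_*\gamma^*E$ is now an equivalence for every $E\in\Dd(1)$. So $\gamma^*$ is fully faithful on $\Dd(1)$. Its image is the localizing subcategory generated by the motives $M(Y)(1)$, which is $\DMe(1)$. \qed

\subsection{From coalgebras without transfers to coalgebras in motives}
\label{sec:proofs}

\subsubsection{}
\label{par:D1}
Let $\Dd'\subset\Dd$ be the full subcategory of objects of the form $\one\oplus E$ with $E\in\Dd(1)$. It is closed under tensor products. The unit $\one$ is the constant sheaf $\QQ$, which has transfers. So by Theorem \ref{thm:C}, every $C\in\Dd'$ lies in the image of $\gamma_*$. Together with \ref{par:quoted}(a) and (b), this gives
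\[
\tag{*}
\Hom_\Dd(B,C)\xrightarrow{\ \sim\ }\Hom_{\DM}(\gamma^*B,\gamma^*C)
\qquad\text{for all }B\in\Dd,\ C\in\Dd'.
\]

If $X$ is pointed and generically acyclic, then $h(X)$ and all its tensor powers lie in $\Dd'$. By (*) and Lemma \ref{lem:powers}(3), we obtain for every motivic space $Y$ an equivalence
\[
\tag{**}
\Hom\big(Y,\Pt h(X)\big)\simeq\Hom_{\coAlg(\DM)}\big(M(Y),M(X)\big).
\]

\subsubsection{Proof of Theorem \ref{thm:A}}
\label{par:Aproof}
The first assertion follows from \ref{par:D1}(**) and Proposition \ref{prop:nilp}. For the second, consider the map
\[
\Hom_{\coAlg(\DM)}\big(M(Y),M(X)\big)\to\Hom_{\CAlg(\DM)}\big(C^*(X),C^*(Y)\big)
\]
given by duality. It is an equivalence when $X$ and $Y$ are both smooth varieties, since their motives are dualizable. Both sides take colimits in $Y$ to limits, so it is an equivalence for every $Y$. \qed

\subsubsection{Proof of Theorem \ref{thm:B}}
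Under the equivalence of Corollary \ref{cor:quillen}, the generically acyclic spaces correspond to the coalgebras with $\bar C\in\Dd(1)\cap\Dd_{\ge2}$. By \ref{par:D1}(*) and Theorem \ref{thm:C}, the functor $\gamma^*$ is a symmetric monoidal equivalence from $\Dd'$ onto the full subcategory of $\DM$ spanned by the objects $\one\oplus N$ with $N\in\DMe(1)$. Its inverse is $\gamma_*$, so it preserves homology sheaves. Passing to coaugmented coalgebras gives the theorem. \qed

\subsubsection{Variant}
\label{var:completion}
Let $X$ be a pointed smooth variety which is $\AA^1$-connected and generically acyclic, but not necessarily nilpotent. If we use paragraph \ref{par:completion} in place of Proposition \ref{prop:nilp}, the argument of paragraph \ref{par:Aproof} shows that the sheaf
\[
U\mapsto\Hom_{\CAlg(\DM)}\big(C^*(X),C^*(U)\big)
\]
is the rational nilpotent completion of $X$. This applies to every smooth proper retract rational variety, since these are $\AA^1$-connected \cite[\S2.3]{AM}. In this generality we make no claim that the homotopy sheaves of the completion are the rationalized homotopy sheaves of $X$; the analogous statement already fails in topology.

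\section{Homotopy sheaves in examples}

\subsection{The cotangent motive}

Let $X$ be a smooth variety with a point $x\in X(k)$, and let $A=C^*(X)$, augmented by $x$. Following Iwanari \cite{Iwanari}, we consider the \emph{cotangent motive}
\[
\LL_x=\one\otimes_A\LL_A\in\DM,
\]
where $\LL_A$ is the cotangent complex of $A$.

\begin{ssProposition}
\label{prop:cotangent}
Assume that $(X,x)$ is nilpotent and generically acyclic. Then for $n\ge2$, the sheaf $\pi_n^{\AA^1}(X,x)\otimes\QQ$ is associated to the presheaf
\[
U\mapsto\pi_0\Hom_{\DM}\big(\LL_x\otimes M(U)[n],\one\big).
\]
In particular, it is a homotopy invariant sheaf with transfers.
\end{ssProposition}

\begin{proof}
Let $R=C^*(U)$. By Theorem \ref{thm:A}, the loop space of $X_\QQ(U)$ at $x$ is the space of lifts of the map $A\to\one\to R$ along the evaluation $R^{S^1}\to R$. The rational cochain algebra of the circle is the split square zero extension $\QQ\oplus\QQ[-1]$. Hence $R^{S^1}\simeq R\oplus R[-1]$ is a split square zero extension, naturally in $R$. By the universal property of the cotangent complex \cite[\S7.3]{HA},
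\[
\Omega_xX_\QQ(U)\simeq\Hom_{\DM}\big(\LL_x,R[-1]\big)\simeq\Hom_{\DM}\big(\LL_x\otimes M(U)[1],\one\big).
\]
We take $\pi_{n-1}$ and sheafify. The presheaf in the statement is homotopy invariant and has transfers, and both properties survive sheafification \cite[Lectures 13 and 22]{MVW}.
\end{proof}

\subsection{Coordinate arrangements and toric varieties}
\label{sec:toric}

\subsubsection{}
Let $K$ be a simplicial complex on the vertex set $\{1,\dots,m\}$ in which every pair of vertices spans an edge. For a face $\sigma\in K$, possibly empty, let $U_\sigma\subset\AA^m$ be the open set on which the coordinates with index outside $\sigma$ are invertible. We put
\[
U_K=\bigcup_{\sigma\in K}U_\sigma,
\]
with base point $x=(1,\dots,1)$. The complement of $U_K$ has codimension at least $3$, so $U_K$ is $\AA^1$-simply connected \cite[Theorem 4.1]{AD}. It is rational, hence generically acyclic.

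Let $S=\QQ[t_1,\dots,t_m]$, with each $t_i$ of weight $1$. The Stanley--Reisner ring $R_K$ is the quotient of $S$ by the monomials whose support is not a face. Its \emph{minimal model} is a resolution $S[y_1,y_2,\dots]\to R_K$ by a free graded-commutative dg algebra over $S$ with decomposable differential \cite[\S7.2]{Avramov}. We let $\varepsilon_{j,q}$ be the number of variables $y_a$ of homological degree $j$ and weight $q$.

\begin{ssProposition}
\label{prop:toric}
For $n\ge2$ we have
\[
\pi_n^{\AA^1}(U_K)\otimes\QQ\;\simeq\;\bigoplus_{j,q\ge1}\Hh^{2q-j-n}\big(\QQ(q)\big)^{\oplus\varepsilon_{j,q}}.
\]
\end{ssProposition}

We give the proof in paragraphs \ref{par:formal}--\ref{par:finite}.

\subsubsection{}
\label{par:formal}
There is a symmetric monoidal, colimit preserving functor $\Phi$ from weight graded complexes of $\QQ$-vector spaces to $\DM$, which sends a line in weight $1$ and degree $0$ to $\QQ(-1)$ \cite[Proposition 5.2]{Iwanari}. We place the $t_i$ in cohomological degree $2$, so that a variable of type $(j,q)$ lies in cohomological degree $2q-j$. We claim that
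\[
\tag{*}
C^*(U_K)\simeq\Phi(A_K),\qquad\text{where } A_K=R_K\otimes^{\mathbf L}_S\QQ,
\]
as augmented algebras.

Since $U_\sigma\cap U_\tau=U_{\sigma\cap\tau}$, Zariski descent gives $C^*(U_K)=\lim_\sigma C^*(U_\sigma)$. The diagram $\sigma\mapsto C^*(U_\sigma)$ is a restriction of the $m$th external tensor power of the arrow $C^*(\AA^1)\to C^*(\Gm)$. The reduced part of $C^*(\Gm)$ is $\QQ(-1)[-1]$, whose symmetric square vanishes. So this arrow is the unit
\[
\one\to\Sym\big(\QQ(-1)[-1]\big).
\]
It is obtained from $\QQ[t]\to\QQ$ by applying first $-\otimes^{\mathbf L}_{\QQ[t]}\QQ$ and then $\Phi$. Both operations commute with finite limits, so for (*) it is enough to show that the derived limit of the rings $\QQ[t_i:i\in\sigma]$ is $R_K$.

This last diagram splits as a sum over monomials whose support $\tau$ is a face. The summand of such a monomial has the value $\QQ$ on the faces containing $\tau$ and vanishes elsewhere. It is right Kan extended from the single face $\tau$, so its derived limit is $\QQ$. This proves (*).

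\subsubsection{}
The algebra $A_K$ is modeled by $\QQ[y_1,y_2,\dots]$, with decomposable differential. Its cotangent complex at the augmentation is therefore the span of the $y_a$, with zero differential. The functor $\Phi$ preserves free algebras and colimits of algebras, so it commutes with forming this complex. Hence
\[
\LL_x\simeq\bigoplus_{j,q}\QQ(-q)[j-2q]^{\oplus\varepsilon_{j,q}},
\]
and the presheaf of Proposition \ref{prop:cotangent} is
\[
U\mapsto\prod_{j,q}H^{2q-j-n}\big(U,\QQ(q)\big)^{\varepsilon_{j,q}}.
\]

\subsubsection{}
\label{par:finite}
To sheafify, we check that this product is finite for each $U$. The group $H^p(U,\QQ(q))$ vanishes for $p>q+\dim U$ \cite[Theorem 3.6]{MVW}, so only the variables with $q-j\le n+\dim U$ contribute.

The homology of the augmentation ideal $\bar A_K$ is $\Tor^S_{>0}(R_K,\QQ)$, which is finite dimensional. The relations of $R_K$ have weight at least $3$, so this homology is concentrated in bidegrees with $q-j\ge2$. The Harrison complex, which computes the cotangent complex, has a filtration whose $r$th graded piece is a summand of $\bar A_K^{\otimes r}[r-1]$. The homology of that piece is finite dimensional and satisfies
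\[
q-j\ge2r-(r-1)=r+1.
\]
So for any bound on $q-j$ there are only finitely many variables. This completes the proof of Proposition \ref{prop:toric}. \qed

\subsubsection{Proof of Corollary \ref{cor:D}}
Let $K$ be the simplicial complex of the fan of $X$. Cox's construction exhibits $U_K$ as a torsor over $X$ under a split torus. Such a torsor induces isomorphisms on $\pi_n^{\AA^1}$ for $n\ge2$ \cite{AD,Wendt}, so Proposition \ref{prop:toric} applies. \qed

\subsection{Two counterexamples}
\label{sec:counter}

\subsubsection{}
\label{par:necessary}
Let $k$ again be any field of characteristic $0$, and let $X$ be a pointed simply connected motivic space for which the first equivalence of Theorem \ref{thm:A} holds. For a Galois cover $U'\to U$ we have $M(U)\simeq M(U')_{hG}$ as coalgebras, and hence $X_\QQ(U)\simeq X_\QQ(U')^{hG}$. The higher homotopy groups of these spaces are $\QQ$-vector spaces. Taking $\pi_2$ and passing to generic points, we find that
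\[
\big(\pi_2^{\AA^1}(X)\otimes\QQ\big)(F)\simeq\big(\pi_2^{\AA^1}(X)\otimes\QQ\big)(F')^G
\]
for every finite Galois extension $F'/F$ of finitely generated fields over $k$.

\subsubsection{Formally real fields}
Suppose that $-1$ is not a sum of squares in $k$, and let $X=\AA^3\smallsetminus0$. This variety is $\AA^1$-simply connected and generically acyclic, and $\pi_2^{\AA^1}(X)$ is the Milnor--Witt sheaf $\mathbf K^{MW}_3$ \cite[Theorem 6.40]{Morel}. The symbol $[-1]^3$ has nonzero signature at any ordering of $k$, so it is not torsion. It becomes torsion over $k(\sqrt{-1})$, which contradicts the conclusion of paragraph \ref{par:necessary}. Thus Theorem \ref{thm:A} holds over a field of characteristic $0$ if and only if $-1$ is a sum of squares in it.

\subsubsection{Spaces which are not generically acyclic}
Let $k$ be arbitrary, and let $E$ be an elliptic curve over $k$. For connected $Y\in\Sm_k$, let $A(Y)$ be the $\QQ$-vector space with basis $E(Y)$, and extend $A$ additively to disconnected schemes. This presheaf is $\AA^1$-invariant and depends only on the generic points of $Y$. It therefore satisfies Nisnevich descent as a complex placed in degree $0$, and $X=K(A,2)$ is a simply connected rational motivic space.

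Choose a quadratic extension $F'/F$ and a point $P\in E(F')$ which is not defined over $F$. For instance, we may take the generic point of $E$ and a double cover $E\to\PP^1$. The sum of the basis vectors of $P$ and of its conjugate is a Galois invariant element of $A(F')$ which does not come from $A(F)$. So the conclusion of Theorem \ref{thm:A} fails for $X$, even over $\CC$.

\begin{thebibliography}{99}

\bibitem{ABH} A. Asok, T. Bachmann and M. J. Hopkins, \emph{On $\PP^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem{AD} A. Asok and B. Doran, \emph{$\AA^1$-homotopy groups, excision, and solvable quotients}, Adv. Math. 221 (2009).

\bibitem{AFH} A. Asok, J. Fasel and M. J. Hopkins, \emph{Localization and nilpotent spaces in $\AA^1$-homotopy theory}, Compos. Math. 158 (2022).

\bibitem{AM} A. Asok and F. Morel, \emph{Smooth varieties up to $\AA^1$-homotopy and algebraic $h$-cobordisms}, Adv. Math. 227 (2011).

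\bibitem{Avramov} L. L. Avramov, \emph{Infinite free resolutions}, in Six Lectures on Commutative Algebra, Progr. Math. 166, Birkh\"auser, 1998.

\bibitem{Ayoub} J. Ayoub, \emph{L'alg\`ebre de Hopf et les groupes de Galois motiviques d'un corps de caract\'eristique nulle, I}, J. reine angew. Math. 693 (2014).

\bibitem{Bachmann} T. Bachmann, \emph{The zeroth $\PP^1$-stable homotopy sheaf of a motivic space}, J. Inst. Math. Jussieu 22 (2023).

\bibitem{BY} T. Bachmann and M. Yakerson, \emph{Towards conservativity of $\Gm$-stabilization}, Geom. Topol. 24 (2020).

\bibitem{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated Categories of Mixed Motives}, Springer, 2019.

\bibitem{DC} I. Dan-Cohen, \emph{Coarse moduli of motivic augmentations}, arXiv preprint, 2026.

\bibitem{DCS} I. Dan-Cohen and T. Schlank, \emph{Rational motivic path spaces and Kim's relative unipotent section conjecture}, Rend. Semin. Mat. Univ. Padova 148 (2022).

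\bibitem{Dwyer} W. G. Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology 13 (1974).

\bibitem{Feld} N. Feld, \emph{Milnor--Witt homotopy sheaves and Morel generalized transfers}, Adv. Math. 393 (2021).

\bibitem{Guzman} G. Guzm\'an, \emph{Rational and $p$-local motivic homotopy theory}, arXiv preprint, 2019.

\bibitem{Hoyois} M. Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. reine angew. Math. 702 (2015).

\bibitem{Iwanari} I. Iwanari, \emph{Motivic rational homotopy type}, Higher Structures 4 (2020).

\bibitem{Levine} M. Levine, \emph{Slices and transfers}, Doc. Math., Extra Volume for A. Suslin (2010).

\bibitem{HTT} J. Lurie, \emph{Higher Topos Theory}, Ann. of Math. Stud. 170, Princeton University Press, 2009.

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{MVW} C. Mazza, V. Voevodsky and C. Weibel, \emph{Lecture Notes on Motivic Cohomology}, Clay Math. Monogr. 2, American Mathematical Society, 2006.

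\bibitem{MorelConn} F. Morel, \emph{The stable $\AA^1$-connectivity theorems}, $K$-Theory 35 (2005).

\bibitem{Morel} F. Morel, \emph{$\AA^1$-Algebraic Topology over a Field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem{MV} F. Morel and V. Voevodsky, \emph{$\AA^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem{Quillen} D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. 90 (1969).

\bibitem{Sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\bibitem{Suslin} A. Suslin, \emph{On the Grayson spectral sequence}, Proc. Steklov Inst. Math. 241 (2003).

\bibitem{VoeCanc} V. Voevodsky, \emph{Cancellation theorem}, Doc. Math., Extra Volume for A. Suslin (2010).

\bibitem{VoeEM} V. Voevodsky, \emph{Motivic Eilenberg--MacLane spaces}, Publ. Math. IH\'ES 112 (2010).

\bibitem{Wendt} M. Wendt, \emph{On the $\AA^1$-fundamental groups of smooth toric varieties}, Adv. Math. 223 (2010).

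\end{thebibliography}

\end{document}
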